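# Kähler homogeneous manifolds have virtually nilpotent fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homogeneous manifold of a connected complex Lie group that admits a Kähler metric, not necessarily invariant, has virtually nilpotent fundamental group. We also show that complexified Margulis spacetimes carry no nonzero closed positive (1,1)-current. This settles questions of Winkelmann, of Gilligan–Miebach–Oeljeklaus and of Ritter. As a further consequence we answer Akhiezer's 1984 question on invariant hypersurfaces.

## 1. Introduction

### Previous results and open problems

Let $G$ be a connected complex Lie group and $J$ a closed complex subgroup. For semisimple $G$, the manifold $G/J$ is Kähler if and only if $J$ is algebraic (Berteloot–Oeljeklaus [BeO]). The reductive case was settled by Gilligan, Miebach and Oeljeklaus [GMO]. For solvable groups the following is known, and we will use it.

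**Theorem S** ([HO], [OR2], [GO]). *Suppose $G$ is solvable and $G/J$ is Kähler. Then $\pi_1(G/J)$ is virtually nilpotent. If moreover $\mathcal O(G/J)=\mathbb C$, then $G/J$ is biholomorphic to an abelian complex Lie group.*

Indeed, the base of the holomorphic reduction is Stein with virtually nilpotent fundamental group [HO], the fibre is a Cousin group [OR2], and the reduction of a finite cover is a principal bundle [GO].

For groups having both a radical and a Levi factor, the known results need extra hypotheses, such as a product structure [OR1] or conditions on the radical orbits [Gi1], [Gi2], [GO]. Ahmadi and Gilligan [AG] prove that $G$ is solvable if $J$ is discrete, $G/J$ is Kähler, and its top nonvanishing $\mathbb Z_2$-homology has codimension at most two.

The basic undecided examples come from Margulis's free groups $\Gamma$ acting properly on $\mathbb R^{2,1}$ by affine isometries [Ma]. Put $X_\Gamma=(\mathrm{SL}_2(\mathbb C)\ltimes\mathbb C^3)/\Gamma$.

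1. Extending Barth–Otte [BaO], Winkelmann [Wi] showed that holomorphic functions on an algebraic group $G$ that are invariant under a Zariski dense subgroup are constant, provided $G/G'$ is reductive and semisimple elements are dense in $G'=[G,G]$. He left open whether $X_\Gamma$ has nonconstant holomorphic functions.
2. In [GMO] it is called "a difficult problem" to decide whether $X_\Gamma$ is Kähler.
3. Ritter [Ri] asked whether the elliptic manifold $\mathbb C^3/\Gamma$ is Stein.

### New results

**Theorem A.** *Let $G$ be any connected complex Lie group and $J$ a closed complex subgroup. If $G/J$ is Kähler, then $\pi_1(G/J)$ is virtually nilpotent. In particular, a discrete subgroup $\Gamma$ with $G/\Gamma$ Kähler is virtually nilpotent.*

The main step is a vanishing theorem. Invariance always refers to right translations unless stated otherwise.

**Theorem B.** *Let $G=G'$ be a connected complex linear algebraic group with radical $U$, and let $\Gamma$ be a Zariski dense subgroup, not necessarily discrete. Identify $G/U$ with a Levi subgroup. Let $N$ be the normal subgroup of $G$ generated by those simple factors in which the projection of $\Gamma$ is unbounded. Then every $\Gamma$-invariant closed positive $(1,1)$-current $T$ on $G$ satisfies $\iota_vT=0$ for all $v\in\mathfrak n$. In particular, $T=0$ if $\Gamma$ is unbounded in every simple factor.*

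**Corollary C.** *(a) If $\Gamma\subset\mathrm{Aff}(\mathbb C^n)$ acts freely and properly discontinuously and $\mathbb C^n/\Gamma$ is Kähler, then $\Gamma$ is virtually nilpotent.*

*(b) Let $\Gamma$ be a nonabelian free group acting properly on $\mathbb R^{2,1}$ by affine isometries. Then $\mathbb C^3/\Gamma$ has no nonzero closed positive $(1,1)$-current. So it is neither Kähler nor Stein, contains no hypersurface, and has only constant meromorphic and plurisubharmonic functions. The same holds for $X_\Gamma$ when $\Gamma\subset\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^3$.*

**Theorem D.** *Let $J$ be a closed complex subgroup of a connected complex Lie group $G$. Suppose that $\mathcal O(G/J)=\mathbb C$ and that $J$ lies in no proper parabolic subgroup. Then every $J$-invariant analytic hypersurface of $G$ is $G'$-invariant.*

Theorem D answers the question of Akhiezer [Ak], as stated in [Gi1]. It was known for nilpotent [Ak], solvable [OR2] and semisimple [HM] groups, with partial results for mixed groups in the papers cited above.

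**Theorem E.** *Let $\Gamma$ be Zariski dense in a connected complex linear algebraic group $G$. If $G/G'$ is reductive, then $\mathcal O(G)^\Gamma=\mathbb C$. If $G=G'$, there is no $\Gamma$-invariant hypersurface.*

This removes Winkelmann's hypothesis on semisimple elements. The hypothesis on $G/G'$ cannot be removed: consider the preimage of $\mathbb Z$ under a surjection $G\to\mathbb C$.

### Method

We follow the strategy of Ahmadi and Gilligan [AG]. They pass to discrete isotropy through the normalizer fibration, use the Kähler condition to eliminate the Levi factor, and finish with the solvable theory. Their reductive-or-parabolic dichotomy enters our proof of Theorem D.

In [AG] the Levi factor is eliminated after reducing to a radical of dimension at most two. To handle any radical, we move to a boundary point of a very large invariant pseudoconvex set and pass to a limit. The limit contains a half-space in the direction of the radical, and a holomorphic disc then gives a contradiction.

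Besides standard facts about algebraic groups [Hu], we use three results.

- A simply connected complex Lie group has a faithful holomorphic linear representation [Ho].
- A connected complex linear Lie group has the same commutator subgroup as its Zariski closure (Chevalley).
- A subgroup of $\mathrm{GL}_n(\mathbb C)$ that is amenable as a discrete group is virtually solvable [Ti].

## 2. Three lemmas

*Pseudoconvex* means locally pseudoconvex. This property of open sets is preserved by holomorphic preimages, increasing unions, and interiors of intersections.

We use Hartogs' theorem. Let $D\subset Z\times\mathbb C$ be pseudoconvex and contain $Z\times\{0\}$, with $Z$ connected. If $r(y)$ is the radius of the largest disc about $0$ in the fibre over $y$, then $-\log r$ is plurisubharmonic (psh) or identically $-\infty$.

**Lemma 2.1.** *Let $N$ be a connected complex Lie group, and let $\eta_1,\dots,\eta_r$ span $\mathfrak n$.*

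*(a) If a pseudoconvex open set $D\subset N$ contains $O\exp(\mathbb C\eta_j)$ for all $j$, where $O\neq\emptyset$ is open, then $D=N$.*

*(b) Suppose $N=N'$. Let $\varphi\not\equiv-\infty$ be psh on $N$, and let $c_j\in\mathbb R$. If $z\mapsto\varphi(g\exp z\eta_j)-c_j\operatorname{Re}z$ is bounded above for each $g$ and $j$, then $\varphi$ is constant.*

*Proof.* (a) Shrinking $O$ and passing to a component, we may assume $O$ and $D$ connected. Apply Hartogs' theorem to $\{(g,z)\in D\times\mathbb C: g\exp z\eta_j\in D\}$. The function $-\log r$ equals $-\infty$ on $O$, hence on $D$. So $D\exp(\mathbb C\eta_j)=D$ for all $j$, and these subgroups generate $N$.

(b) Liouville's theorem gives $\varphi(g\exp z\eta_j)=\varphi(g)+c_j\operatorname{Re}z$. Hence $\varphi(gn)=\varphi(g)+c(n)$ for a homomorphism $c:N\to\mathbb R$. It is trivial because $N=N'$. ∎

The next lemma is a form of Oka's normality theorem; compare [FS].

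**Lemma 2.2.** *Let $\mathcal F$ be a family of smooth closed semipositive $(1,1)$-forms on a complex manifold. The set $D$ of points near which the masses of the forms in $\mathcal F$ are uniformly bounded is pseudoconvex.*

*Proof.* We check the Hartogs figure criterion. Let $(z',w)$ be coordinates near a closed unit polydisc $P$. Suppose $D$ contains the parts of $P$ where $|z'|\le\epsilon$ or $|w|\ge1-\epsilon$. We must show that $D$ contains the interior of $P$.

Take a smooth cutoff $\kappa(w)\geq 0$, compactly supported in the unit disc and equal to $1$ for $|w|\le1-\epsilon$. For $\omega\in\mathcal F$ put
$$m(z')=\int_{\{z'\}\times\{|w|<1\}}\kappa\,\omega .$$
Since $\omega$ is closed, $dm$ is the fibre integral of $d\kappa\wedge\omega$. The trace of $\omega$ dominates all its coefficients, so $\|dm\|_{L^1}$ is bounded uniformly in $\omega$. So is $\int_{|z'|<\epsilon}m$. The Poincaré inequality now bounds $\int m$. Thus $\omega(\partial_w,\overline{\partial_w})$ is uniformly bounded in $L^1$ near any given interior point of $P$.

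For small $\tau\ne0$ the same argument applies in the coordinates $(z'-\tau we_j,w)$. It gives the same bound for the vector $\partial_w+\tau\partial_{z_j}$. These vectors together with $\partial_w$ form a basis, so the trace is bounded in $L^1$ near the point. ∎

The third lemma combines Pansu's rescaling of nilpotent groups with an argument of Bony [Bo].

**Lemma 2.3 (half-spaces).** *Let $W$ be a simply connected nilpotent real Lie group. Let $E_m\subset W$ be nonempty closed sets such that each compact set meets only finitely many of them. After passing to a subsequence, there are $w_m\in E_m$ and a nonzero continuous homomorphism $p:W\to\mathbb R$ such that*
$$p(w)<0\quad\Longrightarrow\quad w_mw\notin E_m\ \text{ for all large }m.$$

*Proof.* Identify $W$ with its Lie algebra. Write it as $\mathfrak w_1\oplus\dots\oplus\mathfrak w_r$, where $\bigoplus_{i\ge j}\mathfrak w_i$ is the $j$-th term of the lower central series. Choose a Euclidean norm making the summands orthogonal, and let $\Delta_t$ act by $t^j$ on $\mathfrak w_j$. The product
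$$x*_ty=\Delta_t(\Delta_t^{-1}x\cdot\Delta_t^{-1}y)$$
is polynomial in $(t,x,y)$. At $t=0$ it is the law of the associated graded group, which is generated by $\mathfrak w_1$. For $y\in\mathfrak w_1$ let $Y_y(x)=\frac{d}{ds}\big|_{s=0}\,x*_0(sy)$.

For large $m$ choose $t_m>0$ so that $F_m=\Delta_{t_m}E_m$ has distance $1$ from $0$. Then $t_m\to0$. Along a subsequence, $\operatorname{dist}(\cdot,F_m)\to\operatorname{dist}(\cdot,F)$ locally uniformly, where $F$ is closed and nonempty and $0\notin F$.

We claim that there are $x_0\notin F$, a point $x\in F$ nearest to $x_0$, and $y\in\mathfrak w_1$ with $\langle x-x_0,Y_y(x)\rangle\ne0$. Suppose not. Let $c(s)$ be an integral curve of $Y_y$ starting in $F$, and put $f(s)=\operatorname{dist}(c(s),F)^2$. If $x\in F$ is nearest to $c(s)$, the upper right derivative of $f$ at $s$ is at most
$$2\langle c(s)-x,\;Y_y(c(s))-Y_y(x)\rangle\le Cf(s)$$
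on bounded intervals. Gronwall's lemma gives $f=0$. So $F$ is stable under right $*_0$-multiplication by $\mathfrak w_1$, and is therefore everything. This contradiction proves the claim.

Move $x_0$ halfway towards $x$, so that $x$ becomes the unique nearest point. Let $x_m\in F_m$ be nearest to $x_0$. Then $x_m\to x$. Put
$$w_m=\Delta_{t_m}^{-1}x_m,\qquad p(w)=\langle x-x_0,Y_{w^{(1)}}(x)\rangle,$$
where $w^{(1)}$ is the $\mathfrak w_1$-component of $w$. Then $p$ is a nonzero homomorphism. For fixed $w$,
$$\Delta_{t_m}(w_mw)=x_m*_{t_m}\Delta_{t_m}w=x_m+t_mY_{w^{(1)}}(x)+o(t_m).$$
The squared distance from this point to $x_0$ is $|x_m-x_0|^2+2t_mp(w)+o(t_m)$. If $p(w)<0$, the point is eventually closer to $x_0$ than $x_m$ is, so it is not in $F_m$. ∎

## 3. The setting for Theorem B

Sections 3–5 prove Theorem B. Since $G$ is perfect, $U$ is unipotent. Passing to a finite cover, write $G=U\rtimes(S_1\times S_2)$ with $S_1,S_2$ simply connected and semisimple. Here $\Gamma$ is unbounded in each simple factor of $S_1$ and bounded in $S_2$. We may assume $S_1\ne\{e\}$.

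The ideal $\mathfrak n$ generated by $\mathfrak s_1$ is perfect. With $U_N=U\cap N$ we have
$$N=U_N\rtimes S_1,\qquad G/U_N=S_1\times G/N.$$
A Zariski dense compact subgroup of a connected complex semisimple group is maximal compact, hence connected and self-normalizing. In particular, the closure $K_2$ of the projection of $\Gamma$ to $S_2$ is a maximal compact subgroup.

We may replace $\Gamma$ by a subgroup of finite index or by $[\Gamma,\Gamma]$. Both operations preserve Zariski density. They also preserve the set of unbounded factors, by the self-normalizing property.

Let $M$ be the identity component, in the usual topology, of the *real* Zariski closure of $\Gamma$. The first operation achieves $\Gamma\subset M$, and the second then replaces $\mathfrak m$ by $[\mathfrak m,\mathfrak m]$. After finitely many steps we have $\Gamma\subset M$ and $\mathfrak m=[\mathfrak m,\mathfrak m]$.

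Let $L$ be the image of $M$ in $G/N$. For $\gamma\in\Gamma$, write $(\gamma_1,\gamma_L)$ for its image in $S_1\times L$.

**Lemma 3.1.** *The group $L$ is closed and is an extension of $K_2$ by a connected unipotent group $U_L$, with $[\mathfrak l,\mathfrak u_L]=\mathfrak u_L$. In particular $L$ is amenable. The image of $\Gamma$ is dense in $L$.*

*Proof.* The group $L$ is the identity component of a real algebraic group. So it is closed, and $U_L=L\cap(U/U_N)$ is connected. Its projection to $S_2$ is closed and contains that of $\Gamma$. This projection lies in $K_2$, because $K_2$ is real algebraic, so it equals $K_2$. Since $\mathfrak l$ is perfect with radical $\mathfrak u_L$, we get $[\mathfrak l,\mathfrak u_L]=\mathfrak u_L$.

Let $L_1$ be the closure of the image of $\Gamma$. By real Zariski density, $\mathfrak l_1$ is an ideal of $\mathfrak l$. The group $L_1/L_1^0$ is discrete in the amenable group $L/L_1^0$, so it is amenable. Its image in $\mathrm{GL}(\mathfrak l/\mathfrak l_1)$ is therefore virtually solvable. That image is Zariski dense in the image of $L$. Hence $\mathfrak l/\mathfrak l_1$ is both solvable and perfect, so it is zero. ∎

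Let $H\subset G$ be the preimage of $L$, and put $W=H\cap U$. Then $H$ is a connected perfect real Lie group containing $\Gamma$, and $W$ is a simply connected nilpotent normal subgroup. We have
$$H/U_N=S_1\times L,\qquad W/U_N=U_L,\qquad H/WN=K_2 .$$
We call the cosets $hN\subset H$ *leaves*. They are complex manifolds, and left and right translations of $H$ map leaves biholomorphically to leaves. If $S_2$ is trivial, as for Margulis groups, then $H=N=G$ and $W=U$.

Call $\gamma\in\Gamma$ *good* if its image in $G/U$ is semisimple. Its Jordan decomposition into commuting elliptic, hyperbolic and unipotent parts has the form
$$\gamma=\varepsilon\,\exp(\xi)\exp(X),\qquad X\in\mathfrak u .$$
Here $\varepsilon$ and $\exp(i\mathbb R\xi)$ lie in the maximal compact subgroup of the diagonalizable algebraic group generated by the semisimple part of $\gamma$. We write $\xi_\gamma$ when $\gamma$ needs to be indicated.

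**Lemma 3.2.** *(a) For good $\gamma$ we have $\xi\in\mathfrak n$ and $X\in\mathfrak w$. There is a compact set $Y_\gamma\subset H$ such that, for all $h\in H$ and $z=x+iy\in\mathbb C$,*
$$h\exp(z\xi)\in\exp(-x\operatorname{Ad}(h)X)\;h\,Y_\gamma\,\gamma^{\lfloor x\rfloor}.\tag{1}$$

*(b) The vectors $\xi_\gamma$, for $\gamma$ good, span $\mathfrak n$ over $\mathbb C$.*

*Proof.* (a) The real Zariski closure of $\Gamma$ contains $\exp(\mathbb RX)$, so $X\in\mathfrak w$. The image of $\gamma$ in $S_2$ is elliptic. Hence the image of $\xi$ in $\mathfrak g/\mathfrak n$ is both semisimple and nilpotent, so it is zero. It follows that $\varepsilon\in H$. With $n=\lfloor x\rfloor$,
$$\exp(z\xi+xX)=\big[\exp(iy\xi)\,\varepsilon^{-n}\exp((x-n)(\xi+X))\big]\gamma^n .$$
The bracket stays in a compact subset of $H$. This gives (1).

(b) The span is $\operatorname{Ad}(\Gamma)$-stable, so it is an ideal of $\mathfrak g$. An ideal that projects onto $\mathfrak s_1$ contains $\mathfrak s_1$. It therefore suffices to show that the span projects nontrivially to each simple factor $\mathfrak s$ of $\mathfrak s_1$.

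Suppose it does not. We use a trace argument of Tits [Ti]. Let $\rho$ be the representation of $G$ on the quotient $\mathfrak s$. Let $Z\subset G$ be the Zariski open set of elements with regular semisimple image in $G/U$. Then $|\operatorname{tr}\rho|\le\dim\mathfrak s$ on $\Gamma\cap Z$.

For each $g\in G$, the set $\Gamma\cap g^{-1}Z$ is Zariski dense. By Burnside's theorem it contains a finite set $F$ such that $\rho(F)$ is a basis of $\operatorname{End}(\mathfrak s)$. The condition $gF\subset Z$ is Zariski open in $g$, so finitely many such sets $F$ serve all $g$.

Thus for each $\gamma\in\Gamma$, one of these sets satisfies $|\operatorname{tr}(\rho(\gamma)\rho(\delta))|\le\dim\mathfrak s$ for all $\delta\in F$. Hence $\rho(\Gamma)$ is bounded, contrary to the definition of $S_1$. ∎

## 4. Large invariant pseudoconvex sets

Call an open set $\Omega\subset H$ *admissible* if $\Omega\Gamma=\Omega$ and its intersection with each leaf is pseudoconvex. Left translates and increasing unions of admissible sets are admissible.

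So is the interior of any intersection $I$ of admissible sets. Indeed, on each leaf, $\operatorname{int}I$ is the increasing union of the leafwise interiors of $\bigcap_{b\in V}b^{-1}I$, as $V$ runs through a decreasing basis of neighbourhoods of $e$ in $H$.

**Theorem 4.1.** *There is a compact set $K\subset H$ such that the only admissible set containing $K$ is $H$.*

We first treat left $W$-invariant sets, and then sets containing a half-space.

**Lemma 4.2.** *There is a relatively compact open set $O\subset H$ such that the only left $W$-invariant admissible set containing $O$ is $H$.*

*Proof.* Choose finitely many good $\gamma$ whose $\xi_\gamma$ span $\mathfrak n$. Choose a relatively compact open set $O_0$ with $WNO_0=H$. Let $O$ contain all the sets $O_0Y_\gamma$. If $\Omega\supset O$ is admissible and left $W$-invariant, then (1) gives $O_0\exp(\mathbb C\xi_\gamma)\subset\Omega$. By Lemma 2.1(a), $\Omega$ contains every leaf meeting $O_0$. Hence $\Omega\supset WNO_0=H$. ∎

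Fix such a set $O$.

**Proposition 4.3.** *Let $p:W\to\mathbb R$ be a nonzero continuous homomorphism. If $\Omega$ is admissible and contains $wO$ whenever $p(w)<0$, then $\Omega=H$.*

*Proof.* For $t\in\mathbb R$ put
$$\Omega_t=\operatorname{int}\{h\in H:\ wh\in\Omega\text{ for all }w\in W\text{ with }p(w)\le-t\}.$$
These sets are admissible and increase with $t$. They satisfy $w\Omega_t=\Omega_{t+p(w)}$ and $\Omega_0\subset\Omega$, and they contain $O$ when $t>0$. By Lemma 4.2 their union is $H$.

Define $\Phi(h)=\inf\{t:h\in\Omega_t\}\in[-\infty,\infty)$. This function is upper semicontinuous and $\Gamma$-invariant, each set $\{\Phi<t\}$ is admissible, and
$$\Phi(wh)=\Phi(h)+p(w)\qquad(w\in W).\tag{2}$$
It suffices to prove $\Phi\equiv-\infty$.

Write $p$ also for its differential. For good $\gamma$ put $a_\gamma(h)=p(\operatorname{Ad}(h)X)$. This function is pluriharmonic on leaves, because $p$ extends to a real linear form on $\mathfrak g$. Since $\Phi$ is bounded above on compact sets, (1) and (2) give
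$$\Phi(h\exp z\xi_\gamma)\le C-a_\gamma(h)\operatorname{Re}z\qquad(z\in\mathbb C),\tag{3}$$
with $C$ uniform for $h$ in a compact set.

**Case 1: $p$ is nontrivial on $U_N$.** Choose $v\in\mathfrak u_N$ with $p(zv)=\operatorname{Re}z$, and fix a leaf $\Lambda$. The set
$$\{(h,z)\in\Lambda\times\mathbb C:\Phi(h)+\operatorname{Re}z<0\}$$
is the preimage of $\{\Phi<0\}$ under $(h,z)\mapsto\exp(zv)h$, so it is pseudoconvex. Apply Hartogs' theorem to discs centred at $z=-R$. It shows that $-R\log(1-\Phi/R)$ is psh or identically $-\infty$ on each domain in $\Lambda$ where $\Phi<R$. These functions decrease to $\Phi$ as $R\to\infty$. So $\Phi|_\Lambda$ is psh or identically $-\infty$.

Assume $\Phi|_\Lambda\not\equiv-\infty$. Suppose the differential of $a_\gamma|_\Lambda$ is nonzero at $h_0$. Choose a holomorphic disc $h(\zeta)$ in $\Lambda$, defined near $|\zeta|\le1$, with $h(0)=h_0$ and
$$a_\gamma(h(\zeta))=a_\gamma(h_0)+\operatorname{Re}(c\zeta+c_2\zeta^2+\cdots),\qquad c\ne0.$$
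Apply the submean inequality to the disc $\zeta\mapsto h(\zeta)\exp(Rc\zeta\,\xi_\gamma)$. By (3),
$$\Phi(h_0)\le C-R\int_0^{2\pi}a_\gamma(h(e^{i\theta}))\operatorname{Re}(ce^{i\theta})\,\frac{d\theta}{2\pi}=C-\frac{R|c|^2}{2}.$$
Letting $R\to\infty$ gives $\Phi(h_0)=-\infty$. This holds on a nonempty open subset of $\Lambda$, which is impossible.

So every $a_\gamma$ is constant on $\Lambda$. By (3) and Lemmas 3.2(b) and 2.1(b), $\Phi$ is a finite constant on $\Lambda$. This contradicts $\Phi(\exp(v)h)=\Phi(h)+1$. Hence $\Phi\equiv-\infty$.

**Case 2: $p$ is trivial on $U_N$.** Now $\Phi$ is a function on $S_1\times L$, and $p$ is a character of $U_L$. Fix a good $\gamma$, and let $\xi_1\in\mathfrak s_1$ be the projection of $\xi_\gamma$.

The function $a=a_\gamma$ factors through $K_2$, since $U_L$ acts trivially on $\mathfrak u_L/[\mathfrak u_L,\mathfrak u_L]$. The $K_2$-average of $p$ is an $L$-invariant form on $\mathfrak u_L=[\mathfrak l,\mathfrak u_L]$, so it vanishes. Thus $a$ has mean zero, and both $\{a\ge0\}$ and $\{a\le0\}$ have nonempty interior in $K_2$. Put
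$$\Gamma_\pm=\{\delta\in\Gamma:\ \pm a\ge0\text{ near }\delta_L^{-1}\}.$$
Since $\Gamma$ has dense image in the compact group $K_2$, finitely many translates of $\Gamma_+$ cover $\Gamma$, and likewise for $\Gamma_-$. Hence both sets have Zariski dense projection to $S_1$.

Let $\delta^\pm\in\Gamma_\pm$. By invariance and (3),
$$\Phi\big(s\exp(z\xi_1)\delta_1^\pm,\;l\big)=\Phi\big(s\exp(z\xi_1),\;l(\delta^\pm_L)^{-1}\big)\le C\quad\text{if }\pm\operatorname{Re}z\ge0,\tag{4}$$
uniformly for $s$ in a compact set and $l$ near $e$.

We now join these two half-planes into a line. Let $U_+$ and $P_-$ be the connected subgroups of $S_1$ corresponding to the negative and the nonnegative eigenvalues of $\operatorname{ad}\xi_1$, respectively. Multiplication $U_+\times P_-\to S_1$ is a Zariski open immersion. So for $(g_+,g_-)$ in a Zariski open neighbourhood of the diagonal of $S_1\times S_1$, there are unique $b_+\in U_+$ and $b_-\in P_-$ with
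$$b_+g_+=b_-g_-=:\sigma .$$
Put $\eta(g_+,g_-)=\operatorname{Ad}(\sigma^{-1})\xi_1$. This is a regular map, and $\eta(e,e)=\xi_1$. By Zariski density, the values of $\eta$ at the pairs $(\delta_1^+,\delta_1^-)$ in its domain span a subspace containing $\xi_1$. For such a pair,
$$s\exp(z\eta)=\big[s\sigma^{-1}\exp(z\xi_1)\,b_\pm\exp(-z\xi_1)\big]\exp(z\xi_1)\,\delta_1^\pm .$$
The bracket is bounded when $s$ is bounded and $\pm\operatorname{Re}z\ge0$. By (4), $\Phi(s\exp z\eta,l)$ is bounded above, uniformly for $z\in\mathbb C$ and $(s,l)$ near $(e,e)$.

Varying $\gamma$, we obtain finitely many such vectors $\eta$ that span $\mathfrak s_1$. By Lemma 2.1(a), some set $\{\Phi<t\}$ contains $S_1\times V$, where $V$ is a neighbourhood of $e$ in $L$. Since $\Gamma$ has dense image in $L$, we get $\Phi<t$ everywhere. By (2), $\Phi\equiv-\infty$. ∎

*Proof of Theorem 4.1.* Suppose the theorem is false. Then there are admissible sets $\Omega_m\ne H$ such that every compact set lies in $\Omega_m$ for large $m$. Put
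$$E_m=\{w\in W:\ w\overline O\not\subset\Omega_m\}.$$
These sets are closed and leave every compact set. They are nonempty, since otherwise Lemma 4.2 applied to $\operatorname{int}\bigcap_{w\in W}w\Omega_m$ would give $\Omega_m=H$.

Take $w_m$ and $p$ from Lemma 2.3. The admissible set
$$\Omega=\bigcup_n\ \operatorname{int}\bigcap_{m\ge n}w_m^{-1}\Omega_m$$
contains $wO$ whenever $p(w)<0$. By Proposition 4.3, $\Omega=H$. Compactness gives $\overline O\subset w_m^{-1}\Omega_m$ for large $m$, contradicting $w_m\in E_m$. ∎

**Corollary 4.4.** *A continuous $\Gamma$-invariant function on $H$ that is psh on leaves is constant on leaves.*

*Proof.* Its strict sublevel sets are admissible, so it is bounded above. Apply Liouville's theorem along the one-parameter subgroups of $N$. ∎

## 5. Proof of Theorem B

Regard $v\in\mathfrak n$ as the $(1,0)$ vector field along the leaves that generates $h\mapsto\exp(zv)h$. A basis $v_1,\dots,v_d$ of $\mathfrak n$ gives a right-invariant frame, holomorphic on leaves. A *leafwise current* is a form along the leaves whose coefficients in this frame are distributions on $H$. We identify functions with distributions by Haar measure, which is bi-invariant because $H$ is perfect. The operators $d,\partial,\bar\partial$ act along the leaves.

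For a leafwise $(1,1)$-current $T$, write $T(v,\bar w)$ for the associated Hermitian form. Positivity means that each $T(v,\bar v)$ is a positive measure. Put $\operatorname{tr}T=\sum_jT(v_j,\bar v_j)$.

Let $\mathcal C$ be the cone of $\Gamma$-invariant closed positive leafwise $(1,1)$-currents, with the weak topology. It is preserved by the left translations $\lambda_g$, $g\in H$. It is also preserved by the smoothings
$$T^\chi=\int_H\chi(g)\,\lambda_g^*T\,dg,\qquad 0\le\chi\in C_c^\infty(H).$$
We show that $\mathcal C=\{0\}$. Suppose otherwise.

**Step 1: $\mathcal C$ has a compact base.** Fix $\chi\neq0$. Put $\ell(T)=\int\theta\,\operatorname{tr}T$, where $0\le\theta\in C_c(H)$ equals $1$ on a large compact set. If that set is large enough, the forms $T^\chi$ with $T\in\mathcal C$ and $\ell(T)\le1$ are uniformly bounded on a neighbourhood of the set $K$ of Theorem 4.1.

For a compact neighbourhood $V$ of $e$, consider the forms $\lambda_b^*T^\chi$ with $b\in V$ and $\ell(T)\le1$. Let $D_V$ be the set of $h\in H$ such that their restrictions to the leaf of $h$ have uniformly bounded mass near $h$. Put $\Omega=\bigcup_VD_V$, a union that increases as $V$ shrinks.

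The set $\Omega$ is open, because $V'D_V\subset D_{V'}$ when $V'V'\subset V$. It is $\Gamma$-invariant, contains $K$, and is leafwise pseudoconvex by Lemma 2.2. By Theorem 4.1, $\Omega=H$.

Integrating over $b$ shows that the forms $T^\chi$ with $\ell(T)\le1$ have locally uniformly bounded mass on $H$. By Fubini's theorem, so do the currents $T$ themselves. Thus $\{T\in\mathcal C:\ell(T)\le1\}$ is compact. In particular $\ell>0$ on $\mathcal C\setminus\{0\}$, and $\{\ell=1\}$ is a compact base.

**Step 2: a current that vanishes along a Borel subalgebra.** Let $B_1$ be a Borel subgroup of $S_1$, and put $B=U_NB_1$. Choose subalgebras $0=\mathfrak a_0\subset\dots\subset\mathfrak a_k=\mathfrak b$, each an ideal of codimension one in the next. Put
$$\mathcal C_j=\{T\in\mathcal C:\ T(v,\bar v)=0\text{ for all }v\in\mathfrak a_j\}.$$
By positivity, the condition is equivalent to $\iota_vT=0$ for $v\in\mathfrak a_j$. We show by induction that $\mathcal C_j\neq\{0\}$.

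Assume this for $j$, and write $\mathfrak a_{j+1}=\mathfrak a_j+\mathbb Cv$. The abelian group $\exp(\mathbb Cv)$ preserves $\mathcal C_j$, and we use the classical fixed-ray argument. By Step 1 and Zorn's lemma, $\mathcal C_j$ contains a minimal nonzero closed invariant convex subcone. By the Schauder–Tychonoff theorem, each group element has an eigenvector in this subcone. By commutativity and minimality, it acts on the subcone as a positive scalar. So there are $0\ne T\in\mathcal C_j$ and $c\in\mathbb C$ with
$$\lambda_{\exp zv}^*T=e^{\operatorname{Re}(cz)}\,T .$$

Take local leafwise holomorphic coordinates with $v=\partial/\partial z_1$. Closedness gives $\partial_r\bar\partial_sT_{1\bar1}=\partial_1\bar\partial_1T_{r\bar s}$. So the $\Gamma$-invariant distribution $f=T(v,\bar v)$ satisfies
$$i\partial\bar\partial f=\tfrac14|c|^2\,T .$$
By Corollary 4.4, all left smoothings of $f$ are constant on leaves. Since $T\ne0$, this forces $c=0$.

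Now consider the $\Gamma$-invariant $(1,0)$-current $\alpha=T(\cdot,\bar v)=\sum_rT_{r\bar1}\,dz_r$. It is closed, because
$$\bar\partial_sT_{r\bar1}=\bar\partial_1T_{r\bar s}=0,\qquad\partial_sT_{r\bar1}=\partial_rT_{s\bar1}.$$
For each left smoothing $\alpha^\chi$, the functions $\alpha^\chi(v_r)$ are $\Gamma$-invariant and holomorphic on leaves. By Corollary 4.4 they are constant on leaves. Then $d\alpha^\chi=0$ says that $\alpha^\chi$ vanishes on $[\mathfrak n,\mathfrak n]=\mathfrak n$. Hence $\alpha=0$ and $T\in\mathcal C_{j+1}$.

**Step 3: descent to a flag manifold.** Take $0\ne T\in\mathcal C_k$. It is closed and annihilated by contraction with $\mathfrak b$ and $\bar{\mathfrak b}$. So it descends to a $\Gamma$-invariant closed positive leafwise current on
$$B\backslash H=Q\times L,\qquad Q=B_1\backslash S_1 .$$
Fix $0\le\psi\in C_c^\infty(L)$. For $l\in L$, integrate $T$ in the $L$-variable against $x\mapsto\psi(xl^{-1})$. This gives a closed positive $(1,1)$-current $T_l$ on $Q$, depending continuously on $l$. Choose $\psi$ so that $T_e\ne0$.

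Right translation by $\gamma_1$ takes $T_l$ to $T_{l\gamma_L}$, and it acts trivially on the cohomology of $Q$. Since $\Gamma$ has dense image in $L$, all the $T_l$ lie in one cohomology class. So they have the same positive mass with respect to a Kähler form on $Q$.

Apply a right-invariant mean on the amenable group $L$ to the family $T_l$. We obtain a nonzero closed positive $(1,1)$-current $T_*$ on $Q$ that is invariant under every $\gamma_1$.

**Step 4: contradiction.** Let $e_j$ span the $B_1$-stable line in the $j$-th fundamental right $S_1$-module. The corresponding line bundles span $H^2(Q,\mathbb R)$. By the $\partial\bar\partial$-lemma, the pull-back of $T_*$ to $S_1$ is $i\partial\bar\partial\varphi$ for a psh function
$$\varphi(s)=\sum_jc_j\log\|e_js\|+u(B_1s),\qquad c_j\in\mathbb R,\quad u\in L^1(Q).$$
For $\gamma\in\Gamma$, the distribution $\varphi(s\gamma_1)-\varphi(s)$ is pluriharmonic and descends to the compact manifold $Q$. It is therefore a constant $c_\gamma$.

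For good $\gamma$, let $\xi_1$ again be the projection of $\xi_\gamma$ to $\mathfrak s_1$. Projecting (1) to $S_1$ shows that $\varphi(s\exp z\xi_1)-c_\gamma\operatorname{Re}z$ is bounded above in $z$. By Lemmas 3.2(b) and 2.1(b), $\varphi$ is constant. So $T_*=0$, a contradiction. Hence $\mathcal C=\{0\}$.

**Conclusion.** Let $T$ be a $\Gamma$-invariant closed positive $(1,1)$-current on $G$, and let $\omega$ be any left smoothing of $T$ on $G$. For every $g\in G$, the restriction of $\lambda_g^*\omega$ to the leaves of $H$ belongs to $\mathcal C$, so it vanishes. Thus $\omega$ vanishes on every coset of $N$. Positivity gives $\iota_v\omega=0$ for $v\in\mathfrak n$. Letting $\omega\to T$ proves Theorem B. ∎

## 6. Fundamental groups and affine quotients

**Proposition 6.1.** *If $\Gamma$ is discrete in a connected complex Lie group $G$ and $G/\Gamma$ is Kähler, then $\Gamma$ is virtually solvable.*

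*Proof.* We may assume that $G$ is simply connected, hence linear, and that the Zariski closure $A$ of $\Gamma$ is connected. Suppose $A$ is not solvable. Its derived series stabilizes at a nontrivial connected perfect algebraic group $G_1$. Some term $\Gamma_1$ of the derived series of $\Gamma$ is Zariski dense in $G_1$.

By Chevalley's theorem, $G_1$ is a complex Lie subgroup of $G$. So $\Gamma_1$ is discrete in $G_1$ and preserves a Kähler form on $G_1$. By Theorem B, $\Gamma_1$ is bounded modulo the radical of $G_1$. It is thus a discrete subgroup of an amenable Lie group, and so is amenable. Being linear, it is virtually solvable. This contradicts its Zariski density in $G_1$. ∎

*Proof of Theorem A.* Take $G$ simply connected, hence linear. Then $\pi:=\pi_1(G/J)=J/J^0$.

*The group $\pi$ is virtually solvable.* Let $I=N_G(J^0)$. The group $(J\cap I^0)/J^0$ is discrete in $I^0/J^0$. The quotient immerses holomorphically in $G/J$, so it is Kähler. By Proposition 6.1, $(J\cap I^0)/J^0$ is virtually solvable.

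The group $G'$ is algebraic, and so is $G'\cap I$, the stabilizer of $\mathfrak j$ in $G'$. Hence $G'\cap I$ has finitely many components, and $[J,J]\cap I^0$ has finite index in $[J,J]$. So $[\pi,\pi]$ is virtually solvable.

Divide $\pi$ by the largest solvable normal subgroup of $[\pi,\pi]$. The quotient has finite commutator subgroup, whose centralizer is solvable and of finite index. Hence $\pi$ is virtually solvable.

*Reduction to a solvmanifold.* Let $B$ be a maximal connected solvable complex subgroup of $J^0$. Such subgroups are conjugate and self-normalizing in $J^0$. So $J_1=N_J(B)$ satisfies $J_1J^0=J$ and $J_1/B\cong\pi$. In particular $J_1$ is virtually solvable.

A subgroup of finite index in $J_1$ therefore maps into a Borel subgroup of $G/\operatorname{Rad}G$. Let $R\subset G$ be the preimage of that Borel subgroup. It is closed, connected and solvable.

The manifold $R/(R\cap J)$ immerses holomorphically in $G/J$, so it is Kähler. By Theorem S, its fundamental group is virtually nilpotent. That group surjects onto $\pi_0(R\cap J)$, whose image in $\pi$ has finite index. ∎

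*Proof of Corollary C.* (a) Let $x_0,\dots,x_n\in\mathbb C^n$ be affinely independent. The map $g\mapsto(g^{-1}x_0,\dots,g^{-1}x_n)$ embeds $\mathrm{Aff}(\mathbb C^n)$ as an open subset of $(\mathbb C^n)^{n+1}$. Pulling back the product of a $\Gamma$-invariant Kähler form shows that $\mathrm{Aff}(\mathbb C^n)/\Gamma$ is Kähler. Apply Theorem A.

(b) Passing to finite index, assume $\Gamma\subset G=\mathrm{SO}_3(\mathbb C)\ltimes\mathbb C^3$. The linear part of $\Gamma$ is not virtually solvable, so it is Zariski dense in $\mathrm{SO}_3(\mathbb C)$. It is unbounded, since $\Gamma$ is discrete and not amenable.

The Zariski closure of $\Gamma$ meets $\mathbb C^3$ in a submodule. If this submodule were zero, the closure would be a Levi subgroup and would fix a point, contradicting properness. So $\Gamma$ is Zariski dense in $G$.

By Theorem B, $G$ carries no nonzero $\Gamma$-invariant closed positive $(1,1)$-current. The same argument applies to $\mathrm{SL}_2(\mathbb C)\ltimes\mathbb C^3$. Currents on $\mathbb C^3/\Gamma$ pull back injectively under the surjective submersion $g\mapsto\Gamma g^{-1}(0)$, so they vanish too.

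Finally, a Kähler form, a hypersurface, or a nonconstant psh function $u$ would give a nonzero closed positive current (in the last case $i\partial\bar\partial e^u$). A nonconstant meromorphic function would give a hypersurface. ∎

## 7. Invariant hypersurfaces

**Proposition 7.1.** *Let $G$ be a connected complex Lie group, and $\Lambda$ a subgroup such that $\operatorname{Ad}\Lambda$ and $\operatorname{Ad}G$ have the same Zariski closure. Let $I$ be the group of all $g\in G$ with $Zg=Z$ for every $\Lambda$-invariant hypersurface $Z$. Then $I$ is a closed complex subgroup, $I^0$ is normal, $G/I$ is Kähler, and $G/I^0$ is nilpotent.*

*Proof.* The group $I$ is closed and contains $\Lambda$. Its Lie algebra is complex by the identity theorem. This algebra is $\operatorname{Ad}\Lambda$-stable, hence an ideal. Dividing by $I^0$, we may assume that $I$ is discrete.

We use the familiar smoothing of hypersurfaces (compare [BeO], [OR2]). Let $\xi\ne0$ be a left-invariant holomorphic vector field. Since $I$ is discrete, $\xi$ fails to be tangent to some $I$-invariant hypersurface $Z$. The positive measure $[Z](\xi,\bar\xi)$ is then nonzero. Given $x\in G$, a suitable left smoothing of $[Z]$ is thus a smooth closed semipositive $I$-invariant form that is positive on $\xi(x)$.

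Countably many such forms suffice for all nonzero tangent vectors. Their sum with rapidly decreasing positive weights is a Kähler form on $G/I$.

By Theorem A, $I$ is virtually nilpotent. By Zariski density, $\operatorname{Ad}G$ is nilpotent, and hence so is $G$. ∎

*Proof of Theorem D.* Let $A$ and $A_1$ be the Zariski closures of $\operatorname{Ad}G$ and $\operatorname{Ad}J$, and let $A_u$ be the unipotent radical of $A$. Suppose $A_1\ne A$. There are three possibilities; the last two form the dichotomy used in [AG].

- If $A_1A_u=A$, then $A/A_1$ is homogeneous under $A_u$, so it is an affine space of positive dimension.
- If $A_1A_u/A_u$ is a proper reductive subgroup of $A/A_u$, then $A/A_1A_u$ is an affine variety of positive dimension.
- If $A_1A_u/A_u$ is not reductive, then $A_1$ lies in a proper parabolic subgroup $P$ of $A$ [Hu, §30].

In the first two cases, a nonconstant regular function pulls back to a nonconstant holomorphic function on $G/J$. In the third case, $G$ acts transitively on $A/P$, because $A'\subset\operatorname{Ad}G$. So $J$ lies in a proper parabolic subgroup of $G$. Each case contradicts a hypothesis, and therefore $A_1=A$.

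Apply Proposition 7.1 with $\Lambda=J$. Then $G/I$ is a Kähler quotient of the nilpotent group $G/I^0$ by a discrete subgroup, and $\mathcal O(G/I)=\mathbb C$. By Theorem S, $G/I$ is biholomorphic to an abelian complex Lie group.

On such a group without nonconstant holomorphic functions, all holomorphic vector fields are invariant, so they commute. Hence $\mathfrak g/\mathfrak i$ is abelian, and $G'\subset I$. ∎

*Proof of Theorem E.* Let $G_\infty$ be the stable term of the lower central series of $G$. By Proposition 7.1, every $\Gamma$-invariant hypersurface is $G_\infty$-invariant. If $G=G'$, then $G_\infty=G$, so there is no such hypersurface.

Considering level sets, we see that every $f\in\mathcal O(G)^\Gamma$ descends to $G/G_\infty$. This connected nilpotent algebraic group is the product of a torus and a unipotent group. If $G/G'$ is reductive, the unipotent factor is trivial. Each character occurring in the Laurent expansion of $f$ is then trivial on $\Gamma$, hence trivial. So $f$ is constant. ∎
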